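\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\title{\bf Outlyingness under arbitrary dependence:\\
can the responsible variables be found?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Once a case has been flagged as an outlier, one would like to find a small set of variables whose removal makes it regular. For a general covariance matrix this is a best subset problem, which is NP-hard. This article shows that a small set can be found efficiently when the contaminated cells lie at random positions, even if there are almost linearly many of them. For \emph{every} $p\times p$ covariance matrix, and up to $p^{1-o(1)}$ contaminated cells with \emph{arbitrary} values, a polynomial time algorithm selects $o(p)$ variables whose removal restores the Mahalanobis distance of the case up to $o(\sqrt p)$. The error bound depends neither on the condition number nor on the size of the contamination.\\
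The method changes the metric so that nearly dependent groups of variables become scarce, and then alternates a convex program with small exhaustive searches. As a consequence, every matrix in general position with $p$ columns and at least $2p/\log p$ rows allows exact polynomial time recovery of sparse vectors on random supports of size $p^{1-o(1)}$. Likewise, every regression design in general position with $n$ cases and at most $n-2n/\log n$ predictors allows $n^{1-o(1)}$ randomly placed gross errors to be corrected exactly. Earlier guarantees for arbitrary matrices concern prediction only, and require the support size to be well below $\sqrt p$.
\end{abstract}

\section{Introduction}

A robust analysis does not end when an outlier has been detected. The analyst still needs to know which measurements caused the alarm, and whether the others can be kept. Debruyne et al.\ (2017) made this question precise. They look for a small set of variables such that the case is no longer outlying once these have been deleted, and they search for it with a sparse regression method called SPADIMO. The same task is central to cellwise robust statistics, where each cell of a case is contaminated independently with some probability (Alqallaf et al., 2009; Hubert et al., 2026). For a given location and scatter, Raymaekers and Rousseeuw (2021) select the cells along a lasso path, and Centofanti et al.\ (2026) select them greedily.

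These procedures work well in simulations, but they come without a guarantee for general dependence between the variables. That dependence matters. With one latent variable, SPADIMO flags variables in the order of their absolute standardized values. Suppose that Gaussian variables come in independent pairs of nearly perfect correlation, and that each contaminated cell is replaced by its mean. The case stays outlying until a member of every broken pair has been removed, so almost all variables get flagged. Other rules handle this example, but no efficient rule can be optimal in general: best subset selection is NP-hard (Natarajan, 1995), and hardness results persist for approximate solutions (Zhang et al., 2014; Foster et al., 2015). These results let an adversary choose the positions of the relevant variables. In the cellwise model the positions are random and only the values are arbitrary. It is therefore natural to ask whether random positions alone make the problem tractable.

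Most of what is known about this question assumes a favorable matrix. Cand\`es and Tao (2005) prove exact recovery under a restricted isometry condition. For random supports, Tropp (2008) assumes low coherence and random signs, and Chen et al.\ (2026) allow arbitrary values for randomly subsampled bounded unitary matrices. The closest result is that of Chandrasekaran et al.\ (2025), who treat \emph{arbitrary} matrices and a random support of size $k$. For a signal of bounded norm, they obtain small prediction error from about $k^4$ observations. Their preconditioner sets aside about $k^2$ variables, and they prove that preconditioners of that kind cannot do with fewer. The approach is thus confined to $k\ll\sqrt p$, and it does not give exact recovery.

In this article the range is extended to $k=p^{1-o(1)}$, with no assumption on the matrix or on the contaminating values. The error bound does not grow with these values, as robustness requires. This also makes it possible to pass to exact recovery.

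Several ingredients have known origins. The change of metric is a regularized version, for random subspaces, of the normalization of Tyler (1987) and Forster (2002); see also Garg et al.\ (2018). Adding sparse combinations of the variables to the dictionary follows Kelner et al.\ (2023). The counting argument uses spread families as in Alweiss et al.\ (2021), and the probabilistic estimate uses symmetrization and contraction as in Talagrand (1990). The convex program combines the penalty of Yuan and Lin (2006) with the constraint of Cand\`es and Tao (2007), and the last step is Maurey's sampling argument. The new elements are a frame bound for all nearly dependent groups of variables, and an iteration that halves the error without enlarging these groups.

The remainder is laid out as follows. Section~\ref{sec:reg} formulates the problem and states the main theorem. Section~\ref{sec:geom} constructs the metric and the groups, and Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:ex} gives applications, and Section~\ref{sec:concl} discusses what remains open. The proofs are in Appendix~\ref{sec:proofs}.

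\section{Explaining an outlier as a regression problem}\label{sec:reg}

Let $\mu\in\R^p$ and $\Sigma\succ0$ be the location and scatter used to measure outlyingness. They are regarded as fixed, and may be robust estimates obtained from other cases. Let $\kappa$ be the condition number of $\Sigma$. The outlyingness of $x\in\R^p$ is $o(x)=\|\Sigma^{-1/2}(x-\mu)\|$. For $T\subseteq[p]=\{1,\dots,p\}$, the outlyingness $o_{-T}(x)$ of the reduced case is defined in the same way, after deleting the variables in $T$ from $x$, $\mu$ and $\Sigma$.

Let $a_1,\dots,a_p$ be the columns of $\Sigma^{-1/2}$, and let $U_T$ be the span of $\{a_j:j\in T\}$. The following identity is standard, and it also underlies the method of Raymaekers and Rousseeuw (2021).

\begin{prop}\label{prop:reg}
For all $x$ and $T$, one has $o_{-T}(x)=\dist(\Sigma^{-1/2}(x-\mu),U_T)$. In particular,
\[
|o_{-T}(z+\delta)-o_{-T}(z)|\le\dist(\Sigma^{-1/2}\delta,U_T)\qquad\text{for all }z,\delta\in\R^p.
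\]
\end{prop}

The observed case is assumed to follow the model
\begin{equation}\label{eq:model}
x=z+\delta,\qquad \delta_j=0\ \text{ for }j\notin S,
\end{equation}
where $S$ contains each index independently with probability $\eps$. The clean case $z$ satisfies
\begin{equation}\label{eq:tail}
\Prob\big(|u^\top\Sigma^{-1/2}(z-\mu)|>\sigma t\big)\le2\exp(-t^2/2)\qquad(\|u\|=1,\ t>0).
\end{equation}
For example, $z\sim N(\mu,\Sigma)$ satisfies \eqref{eq:tail} with $\sigma=1$, and then $o(z)\approx\sqrt p$. Nothing else is assumed about the joint law of $(z,S,\delta)$. In particular, an adversary may choose $\delta$ after seeing $z$ and $S$. The random choices of the algorithm are independent of $(z,S,\delta)$.

\begin{thm}\label{thm:main}
There are absolute constants $C$ and $p_0$ such that the following holds. Let $p\ge p_0$, let $L\ge\log p$ be an integer, and suppose that
\begin{equation}\label{eq:range}
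1/p\le\eps\le\exp\!\big(-C(\log p)^{2/3}(\log L)^{1/3}\big).
\end{equation}
For every $\Sigma\succ0$, under \eqref{eq:model} and \eqref{eq:tail}, Algorithm~1 returns a set $\widehat T$ such that, with probability at least $1-\eps^{1/10}$,
\[
|\widehat T|\le p/L\qquad\text{and}\qquad
\dist(\Sigma^{-1/2}\delta,U_{\widehat T})\le\sigma\eps^{1/4}\sqrt p .
\]
Consequently, $|o_{-\widehat T}(x)-o_{-\widehat T}(z)|\le\sigma\eps^{1/4}\sqrt p$. The input consists of $x,\mu,\Sigma,\sigma$ and $L$. The number of arithmetic operations is bounded by a fixed polynomial in $p$, $\log\kappa$ and $\log(2+o(x)/\sigma)$. For rational input, the running time is polynomial in the input length.
\end{thm}

Two choices of $L$ are of particular interest. With $L=\lceil\log p\rceil$, the expected number of contaminated cells may be as large as
\[
p\,\exp\!\big(-O((\log p)^{2/3}(\log\log p)^{1/3})\big)=p^{1-o(1)}.
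\]
With $\eps=p^{-a}$ for any fixed $a\in(0,1]$, one may take $L=\lfloor p^{(a/C)^3}\rfloor$, so the explanation contains a polynomially small fraction of the variables. In both cases the reduced case is, up to $o(\sigma\sqrt p)$, as outlying as it would have been without contamination.

The following parameters are used from here on:
\begin{gather*}
s=\big\lceil(\log p/\log L)^{1/3}\big\rceil,\qquad D=4s,\qquad
\gamma=L^{-8},\qquad\rho=L^{-18},\qquad q=L^{-21},\\
\Delta=L^{200s},\qquad Z=\Delta^{31s}.
\end{gather*}
No attempt has been made to optimize them. If $C=2.5\cdot10^6$, then \eqref{eq:range} implies
\begin{equation}\label{eq:par}
s\le L,\qquad p\le Z^s,\qquad Z^{100}\le1/\eps\le p.
\end{equation}
Since $L\ge\log p_0$, it may be assumed that $L$ exceeds any given absolute constant.

\section{Sparse directions in a balanced metric}\label{sec:geom}

The vectors $a_j$ can be arbitrarily close to dependent. The first step replaces them by $b_j=M^{-1/2}a_j$ for a suitable $M\succ0$. For $A\subseteq[p]$, let $V_A$ be the span of $\{b_j:j\in A\}$, and let $\Pi_A$ be the orthogonal projection onto $V_A$. Throughout, $R$ denotes a random set that contains each index independently with probability $q$.

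\begin{prop}\label{prop:metric}
From $\Sigma$ and $L$ one can compute, in randomized polynomial time, a matrix $M\succeq I$ and a set $T_0$ such that, with probability at least $1-3/p$:
\begin{itemize}
\item[(i)] $\E\,\Pi_R\preceq3\rho I$, where the expectation is over $R$;
\item[(ii)] $|T_0|\le p/(2L)$, and $\dist(v,U_{T_0})\le2\|M^{-1/2}v\|$ for all $v\in\R^p$.
\end{itemize}
\end{prop}

By (i), no fixed direction is well explained by a random set of variables. By (ii), a small error in the new metric is also small in the Mahalanobis metric, once the variables in $T_0$ have been removed. In the rest of this section and in the next, $M$ and $T_0$ are fixed and satisfy (i) and (ii).

Some groups of variables can still be nearly dependent. To describe them, put $\alpha(A,B)=\|\Pi_A\Pi_B\|$, in operator norm. This quantity increases with $A$ and $B$, and equals $1$ if they intersect.

\begin{defn}
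Two sets are \emph{adjacent}, written $A\sim B$, if $\alpha(A,B)\ge\gamma$. The \emph{connected} sets form the smallest family that contains all singletons and contains $A\cup B$ whenever it contains adjacent sets $A$ and $B$. An \emph{atom} is a connected set with at most $D$ elements, and $\cA$ is the family of atoms. The \emph{clusters} of a set are its maximal connected subsets.
\end{defn}

The next facts will be used repeatedly.
\begin{itemize}
\item[(C1)] The clusters of a set partition it and are pairwise nonadjacent.
\item[(C2)] If a connected set is split into two nonempty parts, these parts are adjacent.
\item[(C3)] A connected set with more than $t\ge1$ elements has a connected subset of size in $(t,2t]$.
\item[(C4)] If at most $2s$ sets $A_i$ are pairwise nonadjacent and $u_i\in V_{A_i}$, then
\[
\sum_i\|u_i\|\le4s\max_i\Big\|\Pi_{A_i}\sum_lu_l\Big\|.
\]
\end{itemize}
Fact (C1) follows from maximality. Fact (C2) follows by induction on the construction of the set: a split of $A\cup B$ either splits $A$, or splits $B$, or separates $A$ from $B$. For (C3), take a smallest set with more than $t$ elements that occurs in the construction. For (C4), project on the space of the longest $u_i$ and use $2s\gamma\le1/2$.

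Although the definition allows about $p^D$ atoms, there are far fewer, and their spaces overlap little.

\begin{prop}\label{prop:frame}
It holds that $\sum_{A\in\cA}\Pi_A\preceq\Delta I$.
\end{prop}

Testing this inequality on $b_j$ shows that each index lies in at most $\Delta$ atoms. Hence $|\cA|\le p\Delta$, and the atoms can be listed in polynomial time by repeated merging. Taking traces against $\Pi_A$ gives
\begin{equation}\label{eq:angles}
\sum_{W\in\cA}\alpha(W,A)^2\le D\Delta\qquad(A\in\cA).
\end{equation}

Call two indices \emph{neighbors} if they belong to adjacent atoms, possibly the same one. Distances between indices refer to the resulting graph, and $N_r(G)$ is the set of indices within distance $r$ of an index or a set $G$. An atom has diameter at most one. By \eqref{eq:angles}, $|N_1(i)|\le\Delta\cdot D\Delta\gamma^{-2}\cdot D\le\Delta^3$. The \emph{zone} $\cZ_j$ is the family of atoms contained in $N_{10s}(j)$. Each zone has at most $Z$ atoms, and each atom lies in at most $Z$ zones.

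An \emph{array} is a family $h=(h_A)_{A\in\cA}$ with $h_A\in V_A$. Put
\[
\bar h=\sum_Ah_A,\qquad\|h\|_1=\sum_A\|h_A\|,\qquad
\|v\|_*=\max_{A\in\cA}\|\Pi_Av\|\quad(v\in\R^p).
\]
Thus $\|v\|_*$ is the largest component of $v$ along a sparse direction supported on an atom. The \emph{local error} of $h$ at $j$ is
\begin{equation}\label{eq:local}
e_j(h)=\max_{W,\,\cN}\Big\|\Pi_W\sum_{A\in\cN}h_A\Big\|,
\end{equation}
where $W\in\cZ_j$, and $\cN$ ranges over the subfamilies of $\cZ_j$ that contain every atom adjacent to $W$.

\begin{prop}\label{prop:random}
With probability at least $1-\eps^{1/5}$, the set $S$ has the following properties:
\begin{itemize}
\item[(S1)] $|S\cap N_{10s}(i)|\le s$ for every $i$;
\item[(S2)] $|S|\le\eps^{3/4}p$;
\item[(S3)] $\displaystyle\sum_{j\in S}e_j(h)\le2s\gamma\|h\|_1+2\eps^{3/4}p\,\|\bar h\|_*$ for every array $h$.
\end{itemize}
\end{prop}

Property (S3) is uniform in $h$, which is why the contaminating values may be adversarial. It says that if two arrays have nearly the same sum, then near $S$ they agree much more closely than their distance would suggest.

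\section{Determining the outlying variables}\label{sec:alg}

A convex program can confuse a contaminated variable with a nearly parallel clean one. The resulting error is proportional to the contamination, so it has to be removed by iteration. Adding variables in each round would create ever larger nearly dependent groups. Instead, each round discards the previous selection and refits it locally.

\subsection{The procedure}

Put
\[
y=M^{-1/2}\Sigma^{-1/2}(x-\mu),\qquad
\nu=\sigma\sqrt{2D\log(2Dp^2\Delta)},\qquad K=s^2+1.
\]
The minimizations below need only be solved to additive accuracy $\nu$ in the objective.

\bigskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
{\bf Algorithm 1}\\
Compute $M$, $T_0$ and the atoms. Start from $T=\emptyset$, and repeat steps (a) to (c) a total of $t_1=\lceil\log_2(\sqrt{p\kappa}\,(p+o(x)/\sigma))\rceil$ times.
\begin{itemize}
\item[(a)] \emph{Fit.} Let $\omega_A=1$ if $A$ is a cluster of $T$, and $\omega_A=K$ for all other atoms. Find an array $c$ minimizing $\sum_A\omega_A\|c_A\|$ subject to $\|y-\bar c\|_*\le\nu$.
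\item[(b)] \emph{Locate.} Give each index $i$ the priority
\[
\pi_i=\max_{W\in\cA,\ i\in W}\Big\|\Pi_W\sum_{A\sim W}c_A\Big\|.
\]
Scan the indices in decreasing order of priority. Make $i$ a \emph{seed}, unless there already is a seed within distance $2$, or there already are $s$ seeds within distance $9s$. Link seeds at distance at most $9$, and call the resulting components \emph{groups}.
\item[(c)] \emph{Refit.} For each group $G$, find a set $B_G\subseteq N_3(G)$ with $|B_G|\le s$ and a vector $v_G\in V_{B_G}$ that minimize
\[
\max_{W\in\cA,\ W\subseteq N_3(G)}\Big\|\Pi_W\Big(v_G-\sum_{A\subseteq N_4(G)}c_A\Big)\Big\|.
\]
Replace $T$ by $T'=\bigcup_GB_G$.
\end{itemize}
Run step (a) once more. Keep each atom $A$ independently with probability $r_A=\min(1,\|c_A\|/\nu)$, and let $T_1$ be the union of the kept atoms. Return $\widehat T=T_0\cup T_1$.
\end{minipage}}
\bigskip

Every group has at most $s$ seeds. Otherwise it would contain $s+1$ linked seeds, at mutual distances at most $9s$, and the last of them would have been rejected. Step (c) therefore examines at most $(s\Delta^9+1)^s\le Z$ sets $B_G$ per group.

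\subsection{Convergence}

Call a set \emph{thin} if it meets every atom in at most $s$ elements. The set $S$ is thin by (S1). Every set $T$ produced by the algorithm is thin, because different groups are at distance at least $10$, so that an atom meets at most one $B_G$. By (C3), the clusters of $T$ have at most $s$ elements, and those of $S\cup T$ have at most $2s$. In particular, all these clusters are atoms.

For $J\subseteq[p]$ put $\xi_J=\sum_{j\in J\cap S}\delta_jb_j$, and let $\xi=\xi_S$. Then $y=\xi+w$ with $w=M^{-1/2}\Sigma^{-1/2}(z-\mu)$. Progress is measured by
\[
\Lambda(T)=\sum_{J\text{ cluster of }S\cup T}\dist(\xi_J,V_{T\cap J}).
\]

\begin{prop}\label{prop:round}
Assume (S1) to (S3) and $\|w\|_*\le\nu$, and put $\tau=\eps^{3/4}p\nu$. Let $T$ be thin, and let $c$ and $T'$ be the results of steps (a) to (c). Then:
\begin{itemize}
\item[(i)] there is an array $c^*$ with $\bar c^*=\xi$, with at most $(s+1)|S|$ nonzero entries, and with $\|c-c^*\|_1\le16s^4\Lambda(T)+28s^3\tau$;
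\item[(ii)] $\Lambda(T')\le\frac12\Lambda(T)+450s^2\tau$.
\end{itemize}
\end{prop}

The magnitude of $\delta$ enters only through $\Lambda(\emptyset)$. It therefore affects the number of rounds, logarithmically, but not the final error.

\section{Examples}\label{sec:ex}

In this section $p$, $L$ and $\eps$ are as in Theorem~\ref{thm:main}, the set $S$ is as in \eqref{eq:model}, and $C'$ is an absolute constant. Each conclusion holds with probability at least $1-2\eps^{1/10}$.

\subsection{Cleaning a case}

Let $\hat x$ minimize $o(\cdot)$ among the vectors that agree with $x$ outside $\widehat T$. This is the usual imputation by Gaussian conditional means.

\begin{cor}\label{cor:clean}
The imputed case satisfies
$(\hat x-z)^\top\Sigma^{-1}(\hat x-z)\le C'\sigma^2p\,(\log L)/L$.
\end{cor}

For Gaussian data, the imputation error is thus negligible compared with the distance of a regular case from the center.

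\subsection{Exact recovery and gross errors in regression}

Without noise, the approximation becomes exact.

\begin{cor}\label{cor:exact}
Fix a matrix $X\in\mathbb Z^{m\times p}$ and a bound $b$. Let $y\in\mathbb Z^m$ be any vector in the span of the columns indexed by $S$, possibly chosen after $S$. Suppose that the entries of $X$ and $y$ have at most $b$ bits. In time polynomial in $m$, $p$ and $b$, one can find a solution of $X\beta=y$ with at most $p/L$ nonzero entries. If every $\lfloor2p/L\rfloor$ columns of $X$ are linearly independent, this is the solution supported on $S$.
\end{cor}

Now consider a regression with $p$ cases and $d\le p-2p/L$ predictors. Suppose that the design is rational and in general position, meaning that every $d$ rows are linearly independent. Let the responses fit the model exactly outside $S$, with arbitrary rational errors of bounded bit length on $S$. Choose $X$ whose kernel is the column space of the design. Every $p-d$ columns of $X$ are then independent, and applying $X$ to the responses leaves only the errors. Corollary~\ref{cor:exact} recovers the errors, and hence the regression coefficients, exactly. No condition on leverage points is needed. In the language of coding theory, every such maximum distance separable code over the rationals can be decoded from $p^{1-o(1)}$ randomly placed errors, even as its rate tends to one.

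\subsection{Sparse regression with an arbitrary design}

\begin{cor}\label{cor:slr}
Let $X\in\R^{n\times p}$ be arbitrary, and let $y=X\beta+g$ with $g\sim N(0,\sigma^2I_n)$. Suppose that $\beta$ is supported on $S$ and that $\|\beta\|\le B$ for a known $B$. One can compute $\hat\beta$ with at most $p/L$ nonzero entries such that
\[
\frac1n\|X(\hat\beta-\beta)\|^2\le C'\sigma^2\,\frac pn\cdot\frac{\log L}{L}.
\]
The number of operations is polynomial in $n$, $p$ and $\log(2+(B\|X\|+\|y\|)/\sigma)$.
\end{cor}

Thus $o(p)$ observations suffice for every design, up to sparsity $p^{1-o(1)}$, and the error bound does not involve the signal strength. For very sparse bounded signals, the method of Chandrasekaran et al.\ (2025) needs fewer observations.

\section{Limitations and conclusions}\label{sec:concl}

It has been shown that no covariance structure prevents an efficient explanation of a cellwise outlier, provided that the contaminated positions are random and their rate satisfies \eqref{eq:range}. The contaminating values may be chosen adversarially and may be of any size.

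Three limitations should be stated. First, a constant contamination rate is not reached. The proof needs every ball of radius $10s$ to contain at most $s$ contaminated cells, and this is the source of the exponent $2/3$ in \eqref{eq:range}. Second, in the presence of noise the selected set has size $o(p)$, but it may be much larger than $S$. The theorem bounds the remaining outlyingness and does not control the level of a $\chi^2$ test applied after selection. Third, the constants are very large. Algorithm~1 establishes that the problem is tractable, but it has not been implemented and is not proposed for use at practical dimensions. Reaching a constant rate, with an explanation of size proportional to $|S|$, remains open.

\appendix
\section{Appendix: Proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:reg}}

Let $u=x-\mu$. By the Schur complement formula, the minimum of $u^\top\Sigma^{-1}u$ over the coordinates of $u$ in $T$ equals $o_{-T}(x)^2$. Changing these coordinates translates $\Sigma^{-1/2}u$ by an arbitrary element of $U_T$, which proves the identity. The second claim is the triangle inequality for the distance to $U_T$. \qed

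\subsection{Proof of Proposition \ref{prop:metric}}

\emph{An increasing sequence.} Let $A_R$ be the matrix with columns $a_j$, $j\in R$. For $M\succ0$ define
\[
M_R=A_R(A_R^\top M^{-1}A_R)^{-1}A_R^\top,\qquad
\Phi(M)=I+\rho^{-1}\E M_R,
\]
with $M_\emptyset=0$. Then $M^{-1/2}M_RM^{-1/2}$ is the projection $\Pi_R$ associated with $M$. Inversion reverses the semidefinite order, so $\Phi$ preserves it. Moreover, for $\lambda>0$,
\[
\min(1,\lambda)\,\Phi(M)\preceq\Phi(\lambda M)\preceq\max(1,\lambda)\,\Phi(M).
\]
The matrix $M^*=2\|\Sigma\|\Sigma^{-1}$ satisfies $M^*\succeq2I$ and $\E M^*_R=qM^*$. Hence $\Phi(M^*)\preceq M^*$. The sequence $M_0=I$, $M_{t+1}=\Phi(M_t)$ is therefore increasing and bounded by $M^*$. Unless $M_{t+1}\preceq2M_t$, the determinant more than doubles in step $t$. Since $\det M^*\le(2\kappa)^p$, one has $M_{t+1}\preceq2M_t$ for some $t\le t_0=\lceil p\log_2(2\kappa)\rceil$.

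\emph{Sampling.} Put $\eta=1/(100(t_0+1))$ and $\hat M_0=I$. Obtain $\hat M_{t+1}$ from the formula for $\Phi(\hat M_t)$ by replacing the expectation with an average over fresh samples of $R$. Apply Hoeffding's inequality to the entries of $\Pi_R$. With polynomially many samples, and with probability at least $1-1/p$, it gives
\[
-\tfrac\eta2\hat M_t\preceq\hat M_{t+1}-\Phi(\hat M_t)\preceq\tfrac\eta2\hat M_t\qquad(t\le t_0).
\]
It follows by induction that $\hat M_t$ lies between $\exp(-2\eta t)M_t$ and $\exp(2\eta t)M_t$. Indeed, if this holds for some $t\le t_0$, then $\Phi(\hat M_t)$ is within the same factors of $M_{t+1}\succeq M_t$. Thus $\hat M_t\preceq2\Phi(\hat M_t)$, so $\hat M_{t+1}$ is within factors $1\pm\eta$ of $\Phi(\hat M_t)$, which completes the induction.

Some $t\le t_0$ therefore satisfies $\hat M_{t+1}\preceq2.2\hat M_t$. Let $M=\hat M_t$ for the first such $t$. Then $M\succeq I$ and $\frac12M\preceq\Phi(M)\preceq3M$, that is,
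\begin{equation}\label{eq:fixed}
\tfrac12I\preceq M^{-1}+\rho^{-1}\E\,\Pi_R\preceq3I.
\end{equation}
This proves (i).

\emph{The set $T_0$.} Let $T_0$ be the union of $n_0=\lceil64\rho^{-1}\log p\rceil$ fresh samples $R_i$. Its size is binomial with mean at most $65p/L^2$. By Chernoff's bound, it is at most $p/(2L)$ with probability at least $1-1/p$.

The matrix Chernoff inequality (Tropp, 2012, Theorem 1.1) concerns a sum of independent positive semidefinite $p\times p$ matrices of norm at most $r$. If its mean is at least $\lambda I$, then the sum is at least $\lambda I/2$, except with probability $p\exp(-\lambda/(8r))$. Put $Y=(\rho n_0)^{-1}\sum_i\Pi_{R_i}$ and $H=M^{-1}+Y$. By \eqref{eq:fixed}, the inequality applies to $H$ with $\lambda=1/2$ and $r=2/(\rho n_0)$. Hence $H\succeq I/4$ with probability at least $1-1/p$.

Given $v$, let $u=M^{-1/2}v$ and $f=H^{-1}u$. Then $v=M^{-1/2}f+M^{1/2}Yf$, and the last term lies in $U_{T_0}$. The first term satisfies
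\[
\|M^{-1/2}f\|^2\le f^\top Hf=u^\top H^{-1}u\le4\|u\|^2.
\]
This proves (ii). \qed

\subsection{Proof of Proposition \ref{prop:frame}}

\emph{Step 1: few atoms contain a given index.} Put $\lambda=D/q$. Fix $j$ and $t\le D$, and let $\cF$ be the family of connected $t$-element sets containing $j$. Write $\cF_F=\{A\in\cF:A\supseteq F\}$.

Suppose that $|\cF|\ge\lambda^t$. Choose an inclusion-maximal $F\ni j$ with $|\cF_F|\ge\lambda^{t-|F|+1}$. Then $|F|<t$, and by maximality
\[
|\cF_{F\cup G}|\le\lambda^{-|G|}|\cF_F|\qquad\text{for all $G$ disjoint from $F$.}
\]
Let $Y$ count the sets $A\in\cF_F$ with $A\setminus F\subseteq R$. Grouping pairs $A,A'$ by $G=(A\cap A')\setminus F$ gives
\[
\frac{\E Y^2}{(\E Y)^2}\le\max_{A\in\cF_F}\sum_{G\subseteq A\setminus F}(\lambda q)^{-|G|}\le(1+1/D)^D<3.
\]
Hence $\Prob(Y>0)\ge1/3$. If $Y>0$, then (C2) gives $\alpha(F,R)\ge\gamma$, so $\tr(\Pi_F\Pi_R)\ge\gamma^2$. However, $\E\tr(\Pi_F\Pi_R)\le3\rho D<\gamma^2/3$, which is a contradiction. Thus each index lies in at most $d=D\lambda^D$ atoms.

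\emph{Step 2: the frame bound.} Let $m>0$ be the largest eigenvalue of $\sum_Aq^{|A|}\Pi_A$, with unit eigenvector $u$. The random vector $v=\sum_{A\subseteq R}\Pi_Au$, summed over atoms, lies in $V_R$ and has mean $mu$. Disjoint atoms contribute independently, and each atom meets at most $Dd$ atoms. Therefore
\[
\E\|v-mu\|^2\le\sum_{A\cap A'\ne\emptyset}\tfrac12\big(q^{|A|}\|\Pi_Au\|^2+q^{|A'|}\|\Pi_{A'}u\|^2\big)\le Ddm.
\]
By the Cauchy--Schwarz inequality,
\[
m^2=\big(\E\langle\Pi_Ru,v\rangle\big)^2\le3\rho\,(m^2+Ddm),
\]
so $m\le Dd$. Finally, $\sum_A\Pi_A\preceq q^{-D}mI\preceq D^2(D/q^2)^DI\preceq\Delta I$. \qed

\subsection{Proof of Proposition \ref{prop:random}}

Put $\theta=\eps^{1/4}\le\gamma$, and let
\[
\cE_j=\{A\in\cA:\alpha(A,W)\ge\theta\text{ for some }W\in\cZ_j\}\supseteq\cZ_j.
\]
By \eqref{eq:angles}, each atom belongs to $\cE_j$ for at most $Z^2\eps^{-1/2}$ indices $j$. There are at most $p\Delta\le Z^{s+1}$ atoms. So, except with probability $(Z^3\eps^{1/2})^{s+1}\le\eps^{1/2}$,
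\begin{equation}\label{eq:mult}
\text{each atom belongs to $\cE_j$ for at most $s$ indices $j\in S$.}
\end{equation}
Applied to singletons, this gives (S1). By Markov's inequality, (S2) fails with probability at most $\eps^{1/4}$.

\emph{Weak interactions.} For an atom $W$ let $f_W(h)=\Pi_W\sum_{A:\,\alpha(A,W)<\theta}h_A$. The main step is to show that, except with probability $2Z^4\theta$,
\begin{equation}\label{eq:weak}
\sum_{j\in S}\sum_{W\in\cZ_j}\|f_W(h)\|\le\gamma\|h\|_1+\eps^{3/4}p\,\|\bar h\|_*\qquad\text{for all }h.
\end{equation}
Choose an orthonormal basis of each $V_W$. For each $j$, list the basis vectors of all $W\in\cZ_j$ as $u_{j,t}$, $1\le t\le Z^2$, padding the list with zeros. Put $\phi_{j,t}(h)=\langle u_{j,t},f_W(h)\rangle$, where $W=W(j,t)$ is the corresponding atom. The left side of \eqref{eq:weak} is at most $\sum_t\sum_{j\in S}|\phi_{j,t}(h)|$.

For $W\in\cZ_j$, the vector $f_W(h)$ differs from $\Pi_W\bar h$ only by terms with $A\in\cE_j$. Hence $|\phi_{j,t}(h)|\le\|\bar h\|_*+\sum_{A\in\cE_j}\|h_A\|$, and
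\begin{equation}\label{eq:mean}
\eps\sum_{j,t}|\phi_{j,t}(h)|\le\eps Z^2p\,\|\bar h\|_*+Z^4\eps^{1/2}\|h\|_1
\le\eps^{3/4}p\,\|\bar h\|_*+\tfrac\gamma2\|h\|_1 .
\end{equation}
It remains to bound the nonnegative variables
\[
Y_t=\sup_{\|h\|_1\le1}\sum_j(1_{\{j\in S\}}-\eps)\,|\phi_{j,t}(h)|.
\]
Let $\chi_j$ be independent random signs. The contraction principle (Ledoux and Talagrand, 1991, Theorem 4.12) states that
$\E\sup_v\big|\sum_j\chi_j|v_j|\big|\le2\,\E\sup_v\big|\sum_j\chi_jv_j\big|$
for $v$ ranging over a bounded set. Together with symmetrization, it gives
\[
\E Y_t\le4\,\E\sup_{\|h\|_1\le1}\Big|\sum_{j\in S}\chi_j\phi_{j,t}(h)\Big|
=4\,\E\max_{A\in\cA}\Big\|\sum_{j\in S}\chi_jg_{j,A}\Big\|,
\]
where $g_{j,A}=\Pi_Au_{j,t}$ if $\alpha(A,W(j,t))<\theta$, and $g_{j,A}=0$ otherwise. Thus $\|g_{j,A}\|\le\theta$. Each atom lies in at most $Z$ zones, so \eqref{eq:angles} gives $\sum_j\|g_{j,A}\|^2\le ZD\Delta\le Z^2$.

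Let $Q$ be a coordinate of $\sum_{j\in S}\chi_jg_{j,A}$ in the basis of $V_A$. Since $\cosh x\le1+x^2$ on $[-1,1]$,
\[
\E\exp(\pm Q/\theta)\le\exp(\eps Z^2/\theta^2)\le\exp(1).
\]
There are at most $Dp\Delta$ such coordinates, so
\[
\E Y_t\le4\sqrt D\,\theta\,(1+\log(2Dp\Delta))\le Z\theta.
\]
By Markov's inequality, $\sum_tY_t\le\gamma/2$ except with probability $2Z^3\theta/\gamma\le2Z^4\theta$. Together with \eqref{eq:mean}, this proves \eqref{eq:weak}.

\emph{Conclusion.} Let $W$ and $\cN$ be as in \eqref{eq:local}. The families $\cN$ and $\{A:\alpha(A,W)\ge\theta\}$ both lie in $\cE_j$, and both contain every atom adjacent to $W$. An atom in just one of them has $\alpha(A,W)<\gamma$. Therefore
\[
e_j(h)\le\|\bar h\|_*+\sum_{W\in\cZ_j}\|f_W(h)\|+\gamma\sum_{A\in\cE_j}\|h_A\|.
\]
Summing over $j\in S$ and using (S2), \eqref{eq:mult} and \eqref{eq:weak} gives (S3). By \eqref{eq:par}, the total failure probability is at most $\eps^{1/2}+\eps^{1/4}+2Z^4\eps^{1/4}\le\eps^{1/5}$. \qed

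\subsection{Proof of Proposition \ref{prop:round}}

Write $\Lambda=\Lambda(T)$. Call a cluster $J$ of $S\cup T$ \emph{active} if it meets $S$, and fix an index $j(J)\in J\cap S$ for each active cluster.

\emph{Step 1: a comparison array.} For an active $J$, project $\xi_J$ onto $V_{T\cap J}$. Split this projection into vectors $c^*_P\in V_P$, where $P$ runs over the at most $s$ clusters of $T$ inside $J$. If $J\not\subseteq T$, let $c^*_J$ be the residual of the projection. If $J\subseteq T$, the residual is zero. Set all remaining entries to zero. By (C4),
\begin{equation}\label{eq:star}
\sum_{A\subseteq J}c^*_A=\xi_J,\qquad\sum_{A\subseteq J}\|c^*_A\|\le5s\|\xi_J\|.
\end{equation}
The array $c^*$ has at most $(s+1)|S|$ nonzero entries, and its entries of weight $K$ have total norm $\Lambda$. It is feasible in step (a), because $y-\bar c^*=w$.

Put $h=c-c^*$, $e_j=e_j(h)$ and $E=\sum_{j\in S}e_j$. Then $\|\bar h\|_*\le2\nu$, and (S3) gives
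\begin{equation}\label{eq:E}
E\le2s\gamma\|h\|_1+4\tau.
\end{equation}

\emph{Step 2: the convex program.} Write $\|h\|_1=H_0+H_1+H_2$. Here $H_1$ is the contribution of the clusters of $T$ inside active clusters, $H_0$ that of the other clusters of $T$, and $H_2$ that of the atoms of weight $K$. Comparing the objective values of $c$ and $c^*$ gives
\begin{equation}\label{eq:opt}
H_0+KH_2\le H_1+2K\Lambda+\nu.
\end{equation}
Let $P$ be a cluster of $T$ inside an active $J$. All atoms adjacent to $P$ lie in $N_1(j(J))$. By (C1), the only one of weight $1$ is $P$ itself. Taking $W=P$ in \eqref{eq:local} yields
\[
\|h_P\|\le e_{j(J)}+\sum_{A\sim P,\ \omega_A=K}\|h_A\|.
\]
If an atom $A$ is adjacent to such a $P$, then $j(J)$ is a neighbor of every element of $A$. By (S1), there are at most $s$ possible $J$, and hence at most $s^2$ possible $P$. Thus $H_1\le sE+s^2H_2$.

Since $K=s^2+1$, inequality \eqref{eq:opt} now gives $H_0+H_2\le sE+2K\Lambda+\nu$. Using $\nu\le\tau$,
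\[
\|h\|_1\le sE+K(H_0+H_2)\le3s^3E+8s^4\Lambda+2s^2\tau.
\]
Insert \eqref{eq:E} and use $56s^4\gamma\le1$. This proves (i), and also
\begin{equation}\label{eq:E2}
E\le32s^5\gamma\Lambda+5\tau.
\end{equation}

\emph{Step 3: the seeds miss only small clusters.} Call an active $J$ \emph{captured} if $j=j(J)$ is within distance $2$ of a seed, and \emph{missed} otherwise. The claim is that
\begin{equation}\label{eq:missed}
\|\xi_J\|\le2e_{j(J)}\qquad\text{for every missed }J.
\end{equation}
By (C1) and \eqref{eq:star}, $\sum_{A\sim J}c^*_A=\xi_J$. Taking $W=J$ in the definition of the priority gives $\pi_j\ge\|\xi_J\|-e_j$.

The index $j$ was rejected although no seed lies within distance $2$ of it. So there are $s$ seeds in $N_{9s}(j)$ with priority at least $\pi_j$. These seeds and $j$ are at mutual distances at least $3$. If each of the seeds were within distance $1$ of $S$, then $N_{9s+1}(j)$ would contain $s+1$ elements of $S$, contrary to (S1). Hence one of the seeds, say $i$, is at distance at least $2$ from $S$.

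No atom containing $i$ is then adjacent to an active cluster, so $c$ may be replaced by $h$ in the definition of $\pi_i$. All atoms in that definition lie in $N_1(i)\subseteq N_{10s}(j)$. Therefore $\pi_j\le\pi_i\le e_j$, which proves \eqref{eq:missed}.

\emph{Step 4: the local fits.} A captured cluster $J$ has $j(J)\in N_2(G)$ for exactly one group $G$, and then $J\subseteq N_3(G)$. Consider a group $G$ that captures at least one cluster. Let $j_G=j(J)$ for one of these clusters, and let $S_G$ be the set of elements of $S$ in all of them. The group has diameter at most $9(s-1)$, so $N_4(G)\subseteq N_{10s}(j_G)$. In particular, $|S_G|\le s$, and $(S_G,\xi_{S_G})$ is a candidate in step (c).

Clusters captured by other groups do not meet $N_4(G)$. Thus $\sum_{A\subseteq N_4(G)}c^*_A$ equals $\xi_{S_G}$ plus entries from missed clusters that meet $N_4(G)$. Moreover, every atom adjacent to an atom $W\subseteq N_3(G)$ lies in $N_4(G)$, so \eqref{eq:local} applies with $\cN=\{A:A\subseteq N_4(G)\}$. By \eqref{eq:star} and \eqref{eq:missed}, the candidate $\xi_{S_G}$ has objective value at most
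\[
\eta_G=e_{j_G}+10s\sum_{J\text{ missed},\ J\cap N_4(G)\ne\emptyset}e_{j(J)}.
\]
A missed cluster meets at most one $N_4(G)$, because the groups are at distance at least $10$. Hence $\sum_G\eta_G\le10sE$.

By the triangle inequality, $\|\Pi_W(\xi_{S_G}-v_G)\|\le2\eta_G+\nu$ for every atom $W\subseteq N_3(G)$. The set $S_G\cup B_G$ has at most $2s$ elements, so its clusters are such atoms. Split $\xi_{S_G}-v_G$ over these clusters. By (C4), the parts have total norm at most $4s(2\eta_G+\nu)$. Similarly, split each missed $\xi_J$ over the clusters of $S$ inside $J$. These parts have total norm at most $8se_{j(J)}$.

Let $v\in V_{T'}$ be the sum of the $v_G$ over the groups that capture a cluster. There are at most $|S|$ such groups. It has been shown that $\xi-v=\sum_Fu_F$, where each $F$ is a connected subset of $S\cup T'$, $u_F\in V_F$, and
\[
\sum_F\|u_F\|\le88s^2E+4s\tau.
\]
Each $F$ lies in a single cluster of $S\cup T'$, and the $b_j$ are linearly independent. The same bound therefore holds for $\Lambda(T')$. By \eqref{eq:E2},
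\[
\Lambda(T')\le2816s^7\gamma\Lambda+444s^2\tau\le\tfrac12\Lambda+450s^2\tau.
\]
This proves (ii). \qed

\subsection{Proof of Theorem \ref{thm:main}}

\emph{The noise.} The matrix $M\succeq I$ is independent of $z$. So \eqref{eq:tail} also holds with $w$ in place of $\Sigma^{-1/2}(z-\mu)$. A union bound over the at most $Dp\Delta$ basis vectors of the atoms gives $\|w\|_*\le\nu$, except with probability $1/p$. A union bound over the coordinates gives $o(z)\le\sigma p$, except with probability $1/p$. Assume these two events and those of Propositions \ref{prop:metric} and~\ref{prop:random}.

\emph{The iteration.} Initially,
\[
\Lambda(\emptyset)\le\sum_j|\delta_j|\,\|b_j\|\le\sqrt{p\kappa}\,\|\Sigma^{-1/2}\delta\|\le\sqrt{p\kappa}\,(o(x)+\sigma p).
\]
After $t_1$ rounds, Proposition~\ref{prop:round}(ii) gives $\Lambda(T)\le\sigma+900s^2\tau\le901s^2\tau$. By part (i), the final array satisfies $\|h\|_1\le Z\tau$, where $h=c-c^*$. Put $k_0=2Z\eps^{3/4}p$. Then
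\[
\|\bar c-\xi\|^2=\sum_A\langle h_A,\bar h\rangle\le2\nu\|h\|_1\le\nu^2k_0,\qquad
\sum_Ar_A\le(s+1)|S|+\|h\|_1/\nu\le k_0.
\]

\emph{The final selection.} The vector $v=\sum_{A\text{ kept}}c_A/r_A$ lies in $V_{T_1}$ and has mean $\bar c$. Furthermore,
\[
\E\|v-\bar c\|^2\le\sum_{0<r_A<1}\|c_A\|^2/r_A\le\nu^2k_0.
\]
Except with probability $2\eps^{1/8}$, at most $k_0\eps^{-1/8}$ atoms are kept and $\|v-\bar c\|^2\le\nu^2k_0\eps^{-1/8}$. Using \eqref{eq:par} and $\nu^2\le Z\sigma^2$, it follows that
\[
|T_1|\le2DZ\eps^{5/8}p\le\frac p{2L},\qquad
4\|\xi-v\|^2\le32Z^2\sigma^2\eps^{5/8}p\le\sigma^2\eps^{1/2}p.
\]
Now $M^{1/2}\xi=\Sigma^{-1/2}\delta$ and $M^{1/2}v\in U_{T_1}$. Proposition~\ref{prop:metric}(ii), applied to $M^{1/2}(\xi-v)$, gives
\[
\dist(\Sigma^{-1/2}\delta,U_{\widehat T})\le2\|\xi-v\|\le\sigma\eps^{1/4}\sqrt p,
\]
and $|\widehat T|\le p/L$. The total failure probability is at most $5/p+\eps^{1/5}+2\eps^{1/8}\le\eps^{1/10}$.

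\emph{Running time.} There are at most $p\Delta\le p^2$ atoms, and at most $Z\le p$ candidate sets per group. The algorithm is aborted if one of its size bounds is exceeded, which can only happen on a failure event above. The problems in steps (a) and (c) are convex programs of polynomial size with explicit norm constraints and objectives. The feasible set in (a) has nonempty interior, since the $b_j$ form a basis. The ellipsoid method (Gr\"otschel et al., 1988) solves these programs to accuracy $\nu$ within the stated time.

For rational input, work with coefficient vectors and with $\Sigma^{1/2}M\Sigma^{1/2}$. This matrix is the inverse of the Gram matrix of the $b_j$, and it obeys a rational recursion. Rounding its iterates upward to polynomially many bits is absorbed in the sampling error in the proof of Proposition~\ref{prop:metric}. Adjacency and the order of the priorities can then be decided exactly. The numbers $\nu$, $t_1$ and $r_A$ may be rounded upward by a factor of at most two, keeping $r_A\le1$, which the slack in the estimates above absorbs. Only the set $T$ passes from one round to the next, so bit lengths do not accumulate. \qed

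\subsection{Proofs of the corollaries}

\emph{Corollary \ref{cor:clean}.} Let $P_T$ be the projection onto $U_T$, and put $w_0=\Sigma^{-1/2}(z-\mu)$. As in Proposition~\ref{prop:reg},
\[
\Sigma^{-1/2}(\hat x-z)=(I-P_{\widehat T})\Sigma^{-1/2}\delta-P_{\widehat T}w_0.
\]
Theorem~\ref{thm:main} bounds the first term, and $\eps^{1/2}\le1/L$. For the second term, there are at most $(3L)^{p/L}$ sets $T$ of size $\lfloor p/L\rfloor$, and the unit sphere of each $U_T$ has a $1/2$-net of size at most $5^{p/L}$. By \eqref{eq:tail} and a union bound, $\|P_Tw_0\|^2=O(\sigma^2p(\log L)/L)$ simultaneously for all $|T|\le p/L$, except with probability $1/p$. \qed

\medskip
For the other two corollaries, let $\eta>0$ and put
\[
\Sigma=(X^\top X+\eta^2I)^{-1},\qquad\mu=0,\qquad x=\Sigma X^\top y,\qquad\delta=\beta.
\]
Write $X_T$ for the columns of $X$ indexed by $T$. Then $\|\Sigma^{1/2}X^\top\|\le1$ and $\|\eta^2\Sigma^{1/2}\beta\|\le\eta\|\beta\|$, and
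\begin{equation}\label{eq:transfer}
\dist(X\beta,\operatorname{span}X_T)\le\dist(\Sigma^{-1/2}\beta,U_T).
\end{equation}

\emph{Corollary \ref{cor:exact}.} By Cramer's rule, there is a solution $\beta$ supported on $S$ with $\|\beta\|\le B$, where $\log B$ is a fixed polynomial in $m$, $p$ and $b$. A squared distance from $y$ to the span of some columns is a ratio of integer Gram determinants. After enlarging $B$, every nonzero distance of this kind is at least $1/B$.

Take $\eta=1/(2pB^2)$. Then $z=x-\beta=-\eta^2\Sigma\beta$ satisfies $o(z)\le\eta B$, so \eqref{eq:tail} holds with $\sigma=\eta B$. Theorem~\ref{thm:main} and \eqref{eq:transfer} give $\dist(y,\operatorname{span}X_{\widehat T})<1/B$. This distance is therefore zero, and Gaussian elimination finds a solution supported on $\widehat T$. By Markov's inequality, $|S|\le p/L$ except with probability $\eps L\le\eps^{1/10}$. Under the independence assumption, there is then only one solution supported on $S\cup\widehat T$. \qed

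\medskip
\emph{Corollary \ref{cor:slr}.} Take $\eta=\sigma/B$. Then $z=x-\beta$ satisfies
\[
\Sigma^{-1/2}z=\Sigma^{1/2}X^\top g-\eta^2\Sigma^{1/2}\beta,
\]
so \eqref{eq:tail} holds with $2\sigma$ in place of $\sigma$. Let $\hat\beta$ be the least squares estimate on $\widehat T$. Then $\|X(\hat\beta-\beta)\|^2$ is the sum of $\dist(X\beta,\operatorname{span}X_{\widehat T})^2$ and the squared norm of the projection of $g$ onto that span. The first term is bounded by Theorem~\ref{thm:main} and \eqref{eq:transfer}, and the second by the union bound used for Corollary~\ref{cor:clean}. \qed

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
\item Alqallaf, F., S. Van Aelst, V. J. Yohai, and R. H. Zamar (2009). Propagation of outliers in multivariate data. \emph{Annals of Statistics} 37, 311--331.
\item Alweiss, R., S. Lovett, K. Wu, and J. Zhang (2021). Improved bounds for the sunflower lemma. \emph{Annals of Mathematics} 194, 795--815.
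\item Cand\`es, E. and T. Tao (2005). Decoding by linear programming. \emph{IEEE Transactions on Information Theory} 51, 4203--4215.
\item Cand\`es, E. and T. Tao (2007). The Dantzig selector: statistical estimation when $p$ is much larger than $n$. \emph{Annals of Statistics} 35, 2313--2351.
\item Centofanti, F., C. H. Da\u{g}{\i}d{\i}r, M. Hubert, and P. J. Rousseeuw (2026). Cellwise robust discriminant analysis. arXiv:2605.30178.
\item Chandrasekaran, G., R. Meka, and K. Stavropoulos (2025). Sparse linear regression is easy on random supports. arXiv:2511.06211.
\item Chen, Z., Y. Zhang, Y. Ji, Z. Dong, and W. Liu (2026). A linear sparsity guarantee on random supports for subsampled unitary matrices. arXiv:2612.01557.
\item Debruyne, M., S. H\"oppner, S. Serneels, and T. Verdonck (2017). Outlyingness: why do outliers lie out? arXiv:1708.03761.
\item Forster, J. (2002). A linear lower bound on the unbounded error probabilistic communication complexity. \emph{Journal of Computer and System Sciences} 65, 612--625.
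\item Foster, D., H. Karloff, and J. Thaler (2015). Variable selection is hard. In \emph{Conference on Learning Theory}.
\item Garg, A., L. Gurvits, R. Oliveira, and A. Wigderson (2018). Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling. \emph{Geometric and Functional Analysis} 28, 100--145.
\item Gr\"otschel, M., L. Lov\'asz, and A. Schrijver (1988). \emph{Geometric Algorithms and Combinatorial Optimization}. Springer.
\item Hubert, M., J. Raymaekers, and P. J. Rousseeuw (2026). Cellwise outliers. arXiv:2604.14182.
\item Kelner, J., F. Koehler, R. Meka, and D. Rohatgi (2023). Feature adaptation for sparse linear regression. arXiv:2305.16892.
\item Ledoux, M. and M. Talagrand (1991). \emph{Probability in Banach Spaces}. Springer.
\item Natarajan, B. K. (1995). Sparse approximate solutions to linear systems. \emph{SIAM Journal on Computing} 24, 227--234.
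\item Raymaekers, J. and P. J. Rousseeuw (2021). Handling cellwise outliers by sparse regression and robust covariance. \emph{Journal of Data Science, Statistics, and Visualisation} 1(3). arXiv:1912.12446.
\item Talagrand, M. (1990). Embedding subspaces of $L_1$ into $\ell_1^N$. \emph{Proceedings of the American Mathematical Society} 108, 363--369.
\item Tropp, J. A. (2008). On the conditioning of random subdictionaries. \emph{Applied and Computational Harmonic Analysis} 25, 1--24.
\item Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. \emph{Foundations of Computational Mathematics} 12, 389--434.
\item Tyler, D. E. (1987). A distribution-free M-estimator of multivariate scatter. \emph{Annals of Statistics} 15, 234--251.
\item Yuan, M. and Y. Lin (2006). Model selection and estimation in regression with grouped variables. \emph{Journal of the Royal Statistical Society B} 68, 49--67.
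\item Zhang, Y., M. J. Wainwright, and M. I. Jordan (2014). Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. In \emph{Conference on Learning Theory}.
\end{list}

\end{document}
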